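# Factoring polynomials modulo prime powers is NP-hard

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that deciding whether a dense monic univariate polynomial is reducible modulo $p^k$ is NP-complete, even when $p$ and $k$ are written in unary. Hence polynomials can be factored modulo prime powers in randomized polynomial time if and only if NP = RP. We also factor a polynomial of degree $n$ in randomized time $2^{O(k^2)}(n\log p)^{O(1)}$ whenever $k\le 2p$ or $p\nmid n$. This extends the known algorithm for $k\le4$.

## 1. Introduction

A monic $f\in\mathbb Z[x]$ of degree $n$ is *reducible modulo $p^k$* if $f\equiv gh \pmod{p^k}$ for some monic nonconstant $g,h$. This is equivalent to reducibility in $(\mathbb Z/p^k)[x]$, where every polynomial that is nonzero modulo $p$ is a unit times a monic polynomial. Dwivedi, Mittal and Saxena [DMS] state the following problem, which goes back to work of von zur Gathen and Hartlieb [GH].

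> **Problem.** Given $f$ and $p^k$, output a nontrivial factor of $f$ modulo $p^k$ in randomized time polynomial in $\deg f$ and $k\log p$.

### Previous results

Hensel's lemma reduces the problem to the case where $f\bmod p$ is a power of an irreducible polynomial. Randomized polynomial-time algorithms were known for:

- $k>v_p(\operatorname{disc}f)$, by von zur Gathen and Hartlieb [GH];
- $k=2$, by Sălăgean [Sa];
- $k\le4$, by Dwivedi, Mittal and Saxena [DMS], who leave $k\ge5$ open;
- linear factors and any $k$, by Berthomieu, Lecerf and Quintin [BLQ];
- factors of bounded degree and fixed $k$, by Chakrabarti, Dwivedi and Saxena [CDS].

Bauch, Nart and Stainsby [BNS, §2] consider the least $k$ for which a given irreducible $p$-adic polynomial is irreducible modulo $p^k$, and they bound it from above. To my knowledge, no hardness result was known for dense polynomials modulo prime powers.

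### New results

**Theorem A.** *Deciding whether a monic $f\in\mathbb Z[x]$, given by all its coefficients, is reducible modulo $p^k$ is NP-complete under deterministic many-one reductions, with $p$ and $k$ in unary. For each fixed $\varepsilon>0$, it remains NP-hard when $f$ is irreducible over $\mathbb Q_p$ and $k\le p^{1+\varepsilon}$.*

A factorization can be checked in polynomial time, so the Problem has a positive answer if and only if NP = RP. Theorem A also shows that computing the least exponent considered in [BNS] is NP-hard. Its proof shows that deciding whether a given factor of $f\bmod p$ lifts modulo $p^k$ is NP-complete.

**Theorem B.** *Suppose that $k\le2p$ or $p\nmid n$. There is a randomized algorithm, with expected running time $2^{O(k^2)}(n\log p)^{O(1)}$, that either outputs a nontrivial factorization of $f$ modulo $p^k$ or declares $f$ irreducible. If $f$ is reducible modulo $p^k$, it outputs a factorization with probability at least $1/2$.*

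The condition $k\le 2p$ holds for every prime when $k\le4$. For any fixed $k$ it excludes only finitely many primes. Under this condition, recursion gives a complete factorization into irreducibles.

Two cases remain open: the complexity for a fixed prime such as $p=2$, and, for fixed $k\ge5$, the primes $p<k/2$ that divide $n$.

### Method

Throughout, $v$ is the $p$-adic valuation with $v(p)=1$. By Gauss's lemma, $f$ is reducible modulo $p^k$ exactly when the ball
$$\mathcal B(f,k)=\{f+p^k\rho:\ \rho\in\mathbb Z_p[x],\ \deg\rho<\deg f\}$$
contains a polynomial that is reducible over $\mathbb Q_p$. We use the same notation over unramified extensions of $\mathbb Z_p$.

We apply the idea behind Stainsby's construction of integral bases [St], which extends work of Okutsu [Ok]: products of key polynomials form a basis that is both *triangular* and *reduced*. Triangularity makes divisibility by $p^k$ a condition on each coordinate. Reducedness does the same for the valuation at a root. Together they show that the freedom in $\mathcal B(f,k)$ at each valuation is an explicit subspace of a finite field. We need only the case of a single valuation.

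In §2 we make two of these subspaces interact through a quadratic equation. In §3 we show that, under the hypothesis of Theorem B, the subspaces can be examined one at a time by a greedy algorithm. Like Stainsby's MaxMin algorithm, it never backtracks. The proof in §2 does not rely on the general theory of key polynomials.

## 2. Proof of Theorem A

Membership in NP is clear. We reduce from Exact Cover [Ka]: given $S_1,\dots,S_N\subseteq\{1,\dots,u\}$, decide whether some subfamily partitions $\{1,\dots,u\}$. We may assume that $N\ge3$ and that every $S_i$ is nonempty and proper.

Fix an integer $\kappa\ge 2/\varepsilon$. Put
$$t=N-2,\qquad m=\max(2N,u),$$
and let $p$ be the least prime with $p\equiv1\pmod{m^\kappa}$. By Linnik's theorem, $p=m^{O(\kappa)}$. Note that $2t<m<p$. Put
$$k=p(m+1)-t .$$
Then $k\le pm^2\le p^{1+\varepsilon}$.

The polynomial $T^p-T-1$ is irreducible modulo $p$. Let $\omega$ be a root, and put $O=\mathbb Z_p[\omega]$ and $K=\mathbb Q_p(\omega)$. Then $K/\mathbb Q_p$ is unramified, with residue field $\mathbb F_q$ where $q=p^p$.

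### 2.1. A quadratic equation over $\mathbb F_q[z]$

This step adapts the hardness proof for two-valued interpolation of Goldreich, Rubinfeld and Sudan [GRS]. The resulting equation is a polynomial analogue of that of Manders and Adleman [MA].

In $\mathbb F_q$, put
$$b_i=\sum_{j\in S_i}\bar\omega^{\,j-1},\qquad b=\sum_{j=1}^u\bar\omega^{\,j-1}.$$
Since $N,u<p$, a vector $\epsilon\in\{0,1\}^N$ describes an exact cover if and only if $\sum\epsilon_ib_i=b$.

In $\mathbb F_q[z]$, let $Q=\prod_{i=1}^N(z-i)$ and $U=-bz^{N-1}$. Let $V$ be the polynomial of degree less than $N$ with
$$V(i)=U(i)+Q'(i)b_i\qquad(1\le i\le N).$$
Put $B=-U-V$ and $C=UV\bmod Q$.

**Lemma 1.** *An exact cover exists if and only if there are $y,h\in\mathbb F_q[z]$ of degree at most $t$ such that*
$$y^2+By+C=Qh. \tag{1}$$
*Every solution has $2y+B\ne0$. Moreover $C\neq0$.*

*Proof.* The polynomial $Q$ divides $y^2+By+C$ exactly when there is an $\epsilon\in\{0,1\}^N$ with
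$$y(i)=U(i)+\epsilon_iQ'(i)b_i\quad\text{for all }i .$$
Each $\epsilon$ determines one such $y$ of degree less than $N$. By Lagrange interpolation, its coefficient of $z^{N-1}$ is $-b+\sum\epsilon_ib_i$. Thus $\deg y\le t$ exactly when $\epsilon$ is an exact cover. In that case the left side of (1) has degree at most $2N-3$, so $\deg h\le t$.

For a solution, $(2y+B)(1)=\pm Q'(1)b_1\neq0$. Also $C(1)=b\,(b-Q'(1)b_1)\ne0$, because $b$ and $b_1$ are linearly independent over $\mathbb F_p$. ∎

### 2.2. Passing to a finite field

Let $\gamma\in\{1,\dots,p-1\}$ be a primitive root modulo $p$, and let $\zeta\in\overline{\mathbb F}_p$ satisfy $\zeta^m=\gamma$. The element $\eta=\gamma^{(p-1)/m}$ has order $m$ modulo $p$, and
$$\zeta^p=\eta\zeta,\qquad \zeta^q=\eta^p\zeta=\eta\zeta .$$
Hence $z^m-\gamma$ is irreducible over $\mathbb F_q$. Put
$$E=\mathbb F_q(\zeta),\qquad W=\mathbb F_q+\mathbb F_q\zeta+\dots+\mathbb F_q\zeta^t .$$
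Since $\zeta^p=\eta\zeta$, the map $y\mapsto y^p$ permutes $W$. Define
$$\bar A(Y)=\frac{Y^2+B(\zeta)Y+C(\zeta)}{Q(\zeta)}\in E[Y].$$

When $\deg y,\deg h\le t$, both sides of (1) have degree at most $2N-2<m$. So (1) holds if and only if it holds at $z=\zeta$, and Lemma 1 gives the following.

**Lemma 2.** *An exact cover exists if and only if some $y\in W$ has $\bar A(y)\in W$. Every such $y$ has $\bar A'(y)\ne0$. Moreover $\bar A(0)\ne0$.* ∎

### 2.3. The polynomial over $O$

Choose $A(Y,z)=\sum_{i=0}^2A_i(z)Y^i$, with $A_i\in\mathbb Z[\omega][z]$ of degree less than $m$, whose reduction at $z=\zeta$ is $\bar A(Y)$. Take all its integer coefficients in $[0,p)$. Define
$$\phi=x^{2m}-\gamma p^m,\qquad 
f_0=\phi^p+x\sum_{i=0}^2p^{(m+1)(p-i)}A_i(x^2/p)\,\phi^i .$$
The second summand lies in $p\,\mathbb Z[\omega][x]$ and has degree less than $6m$. Thus $f_0$ is monic of degree $2mp$, and $f_0\equiv x^{2mp}\pmod p$.

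Let $F=f_0+p^k\rho$ be any element of $\mathcal B(f_0,k)$, with $\rho\in O[x]$. In terms of
$$z=\frac{x^2}{p},\qquad Y=\frac{\phi}{p^{m+1}}=\frac{z^m-\gamma}{p},$$
we have the identity
$$p^{-p(m+1)}F=Y^p+xA(Y,z)+p^{-t}\rho(x). \tag{2}$$

Write $\rho=\sum c_jx^j$ and put $\sigma=\min_j\bigl(v(c_j)+j/2\bigr)$, with $\sigma=\infty$ if $\rho=0$.

**Lemma 3.** *Let $\theta$ be a root of $F$, and let $L=K(\theta)$.*

1. *We have $v(\theta)=1/2$, and the residue of $\theta^2/p$ is a root of $z^m-\gamma$. In particular, $2m$ divides $[L:K]$.*
2. *If $F$ is reducible over $K$, then the ramification index of $L/K$ is prime to $p$.*
3. *If $\sigma<m$, then $v(\rho(\theta))=\sigma$.*

*Proof.* The monic polynomial $p^{-pm}F(\sqrt p\,X)$ equals
$$(X^{2m}-\gamma)^p+\sqrt p\,X\sum_{i=0}^2p^{p-i}A_i(X^2)(X^{2m}-\gamma)^i+p^{p-t}\rho(\sqrt p\,X).$$
It has integral coefficients and reduces to $(X^{2m}-\gamma)^p$. This gives the valuation and the residue in (1). So the ramification index of $L/K$ is even and its residue degree is divisible by $m$, which completes (1).

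If $p$ also divides the ramification index, then $[L:K]\ge2mp=\deg F$. This proves (2).

For (3), the indices $j$ that attain $\sigma$ all have the same parity and satisfy $j\le2\sigma<2m$. Divide $\rho(\theta)$ by $p^{\lfloor\sigma\rfloor}$ if that parity is even, and by $p^{\lfloor\sigma\rfloor}\theta$ if it is odd. The residue of the quotient is a nonzero polynomial over $\mathbb F_q$ of degree less than $m$, evaluated at a root of $z^m-\gamma$. It is therefore nonzero. ∎

Part (3) is the reducedness property mentioned in the introduction.

**Proposition 4.** *If some $F\in\mathcal B(f_0,k)$ is reducible over $K$, then an exact cover exists. The polynomial $f_0$ itself is irreducible over $K$.*

*Proof.* Let $F$ be reducible, with a root $\theta$, and let $L=K(\theta)$. We now write $z,Y\in L$ for the values at $x=\theta$, and identify the residue of $z$ with $\zeta$. By (2),
$$Y^p+\theta A(Y,z)+p^{-t}\rho(\theta)=0. \tag{3}$$
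By Lemma 3(2), no element of $L^\times$ has a valuation with denominator divisible by $p$.

Suppose first that $\sigma<t$. By Lemma 3(3), the last term of (3) has valuation $\sigma-t<0$. This forces $v(Y)<0$. Since $A$ is quadratic in $Y$, we then have $v(Y^p)<v(\theta A(Y,z))$. Consequently
$$v(Y)=-\frac{2(t-\sigma)}{2p},$$
where $2(t-\sigma)$ is an integer between $1$ and $2t<p$. This is impossible.

Hence $\sigma\ge t$. Write
$$p^{-t}\rho(x)=R_0(x^2/p)+xR_1(x^2/p).$$
The coefficient of degree $l$ in $R_i$ is $c_{2l+i}\,p^{l-t}$. If nonzero, its valuation is an integer that is at least $\sigma-t-\tfrac12$, so it is nonnegative. For $l>t$ the valuation is positive. Thus $R_0$ and $R_1$ have coefficients in $O$, and their reductions have degree at most $t$. Equation (3) now shows that $Y$ is integral.

From $z^m=\gamma+pY$ we get $z^p\equiv\eta z\pmod p$. Since $\mathbb F_q$ is perfect, we can choose $y=\sum_{l\le t}y_lz^l$, with $y_l\in O$, such that
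$$y^p\equiv\sum_{l\le t} y_l^p\eta^lz^l\equiv-R_0(z)\pmod p .$$
By (3),
$$(Y-y)^p\equiv Y^p+R_0(z)=-\theta\bigl(A(Y,z)+R_1(z)\bigr)\pmod p .$$
In particular, $\bar Y=\bar y\in W$. If $A(Y,z)+R_1(z)$ were a unit, we would have $v(Y-y)=1/(2p)$, which is again impossible. Therefore
$$\bar A(\bar y)=-\bar R_1(\zeta)\in W,$$
and Lemma 2 gives an exact cover.

If $f_0$ were reducible, this argument with $\rho=0$ would give $\bar y=0$ and $\bar A(0)=0$. That contradicts Lemma 2. ∎

**Proposition 5.** *If an exact cover exists, then some $F\in\mathcal B(f_0,k)$ has a factor of degree $2m$ over $K$.*

*Proof.* By Lemma 2, there is a $\bar y\in W$ with $\bar A(\bar y)\in W$ and $\bar A'(\bar y)\ne0$. Since $\bar y^p\in W$, there are $R_0,R_1\in O[z]$ of degree at most $t$ with
$$\bar R_0(\zeta)=-\bar y^p,\qquad \bar R_1(\zeta)=-\bar A(\bar y).$$
The polynomial $\rho=p^t\bigl(R_0(x^2/p)+xR_1(x^2/p)\bigr)$ lies in $O[x]$ and has degree at most $2t+1$. Put $F=f_0+p^k\rho$.

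Let $z_0$ be the root of $z^m-\gamma$ that lifts $\zeta$, and let $\varpi^2=pz_0$. The field $K(z_0)$ is unramified of degree $m$ over $K$. The field $M=K(z_0,\varpi)$ has degree $2m$ over $K$ and has uniformizer $\varpi$. We show that $F$ has a root in $M$.

Since $p\nmid 2m$, the binomial series
$$x(Y)=\varpi\,(1+pY/\gamma)^{1/(2m)}$$
has coefficients in $O_M$ that tend to zero. It satisfies
$$\phi(x(Y))=p^{m+1}Y,\qquad x(Y)\equiv\varpi \pmod p,\qquad x(Y)^2/p\equiv z_0\pmod p .$$
By (2), the series $G(Y)=p^{-p(m+1)}F(x(Y))$ therefore has the form
$$G(Y)=Y^p+R_0(z_0)+\varpi\bigl(A(Y,z_0)+R_1(z_0)\bigr)+pH(Y),$$
where $H$ has coefficients in $O_M$ that tend to zero.

Lift $\bar y$ to $y_0\in O[z_0]$. Both $y_0^p+R_0(z_0)$ and $A(y_0,z_0)+R_1(z_0)$ lie in this unramified ring and have residue zero. So both are divisible by $p$. It follows that $\varpi^{-2}G(y_0+\varpi T)$ has integral coefficients tending to zero, and that
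$$\varpi^{-2}G(y_0+\varpi T)\equiv c+\bar A'(\bar y)\,T\pmod\varpi$$
for some $c\in E$. Since $\bar A'(\bar y)\ne0$, Hensel's lemma gives a zero $T\in O_M$.

Thus $F$ has a root in $M$. By Lemma 3(1), this root has degree exactly $2m$ over $K$. ∎

### 2.4. Descent to $\mathbb Z$

Let $\tau$ range over $\operatorname{Gal}(K/\mathbb Q_p)$, acting on coefficients, and put
$$f(x)=\prod_\tau\tau\bigl(f_0(x-\omega)\bigr).$$
This is a resultant with $T^p-T-1$. So $f$ lies in $\mathbb Z[x]$ and can be computed in polynomial time. It is monic of degree $2mp^2$, and
$$f\equiv(x^p-x-1)^{2mp}\pmod p .$$

If $F_0\in\mathcal B(f_0,k)$ is reducible over $K$, then the norm of $F_0(x-\omega)$ lies in $\mathcal B(f,k)$ and is reducible over $\mathbb Q_p$.

Conversely, let $F\in\mathcal B(f,k)$. The polynomials $(x-\tau\omega)^{2mp}$ are pairwise coprime modulo $p$. By Hensel's lemma, $F=\prod_\tau F_\tau$ over $O$, with $F_\tau$ monic and $F_\tau\equiv(x-\tau\omega)^{2mp}\pmod p$. Such a lift is unique both over $O$ and over $O/p^k$. Therefore
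$$F_\tau=\tau(F_1)\qquad\text{and}\qquad F_1(x+\omega)\in\mathcal B(f_0,k).$$
If $F_1$ is irreducible over $K$, then the Galois group permutes the distinct irreducible factors $F_\tau$ transitively. In that case $F$ is irreducible over $\mathbb Q_p$.

By Propositions 4 and 5, $f$ is irreducible over $\mathbb Q_p$, and it is reducible modulo $p^k$ if and only if an exact cover exists. Moreover, the factor $(x^p-x-1)^{2m}$ of $f\bmod p$ lifts to a factor modulo $p^k$ exactly when an exact cover exists. This proves Theorem A. ∎

## 3. Proof of Theorem B

The notation of §2 is no longer in force.

### 3.1. Facts about Okutsu frames

Let $f\in\mathbb Z_p[x]$ be monic and irreducible of degree $n$, with $f\bmod p$ reducible. Fix a root $\theta$, and put $w(g)=v(g(\theta))$. Define
$$\delta(f)=n\cdot\max\{w(g)/\deg g:\ g\in\mathbb Z_p[x]\text{ monic},\ 0<\deg g<n\}.$$
We use the following published results.

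**(F1) Frames** ([Ok], [GMN1], [BNS, §§1–2]). There are monic irreducible $\phi_1,\dots,\phi_r\in\mathbb Z_p[x]$, with $\phi_1$ irreducible modulo $p$. Their degrees satisfy $m_1<\dots<m_r<m_{r+1}=n$, and each divides the next. Put
$$\lambda_i=w(\phi_i),\qquad a_i=n/m_i,\qquad \delta_i=a_i\lambda_i .$$
Then $0<\delta_1<\dots<\delta_r=\delta(f)$.

Let $\alpha_i$ be a root of $\phi_i$. Let $\Gamma_i$ and $E_i$ be the value group and residue field of $\mathbb Q_p(\alpha_i)$. Then $w(g)=v(g(\alpha_i))$ whenever $\deg g<m_i$. The residue of $\alpha_i$ generates the subfield $\mathbb F_q\subseteq E_i$, where $q=p^{m_1}$.

Finally, the $\phi_i$-expansion $f=\sum_j b_j\phi_i^j$, with $\deg b_j<m_i$, satisfies $w(b_j)\ge(a_i-j)\lambda_i$.

**(F2) The reduced triangular basis** ([Ok], [St, §§1–2]). The products
$$x^{j_0}\phi_1^{j_1}\cdots\phi_r^{j_r},\qquad 0\le j_0<m_1,\quad 0\le j_i<m_{i+1}/m_i,$$
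give one monic polynomial $g_j$ of each degree $j<n$. They satisfy $w(g_j)=\sum_{i\ge1} j_i\lambda_i$, and
$$w\Bigl(\sum c_jg_j\Bigr)=\min_j\bigl(v(c_j)+w(g_j)\bigr)\qquad(c_j\in\mathbb Q_p).$$

**(F3) Residual polynomials** ([GMN2, §§2–3], with the normalization of [Na, §5]). Let $i\ge2$ and $s\in\Gamma_i$, with $\delta_{i-1}<s\le\delta_i$. Let $e$ be the least positive integer with $es/a_i\in\Gamma_i$, and put $d=a_i/e$. Fix $u\in\mathbb Q_p(\alpha_i)$ with $v(u)=s/d$.

A monic $F\in\mathbb Z_p[x]$ of degree $n$ is *$s$-admissible* if its $\phi_i$-expansion $\sum b_j\phi_i^j$ satisfies $w(b_j)\ge(a_i-j)s/a_i$ for all $j$. Its residual polynomial is the monic polynomial
$$R_s(F)=\sum_{l=0}^d\overline{b_{le}(\alpha_i)/u^{d-l}}\;y^l\in E_i[y].$$
The theorems of the polygon and of the residual polynomial give the following.

- **(a)** If $R_s(F)$ is irreducible and different from $y$, then $F$ is irreducible.
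- **(b)** If $R_s(F)$ has two distinct monic irreducible factors, then $F$ is reducible.
- **(c)** If $R_s(F)$ is $y$ or a proper power of an irreducible polynomial, and $F$ is irreducible, then $\delta(F)>s$.
- **(d)** $R_{\delta_i}(f)=\psi^{\,n/m_{i+1}}$ for some irreducible $\psi\ne y$.

**(F4) Computation** ([BNS]). For a monic separable integer polynomial, the $p$-adic factors and their frames can be computed to any given precision. The expected time is polynomial in the input size, $\log p$ and the precision.

### 3.2. Testing the frame

**Lemma 6.** *Suppose that no $\phi_i$ divides $f$ modulo $p^k$. Then:*

1. *$\delta_1<k$, and $\delta_i<k+\lambda_i$ for all $i$. In particular, $\delta(f)<2k$.*
2. *$a_i\,[E_i:\mathbb F_q]<k$ for all $i\ge2$.*
3. *If $k\le2p$ or $p\nmid n$, then $p\nmid a_i$ whenever $\delta_i\ge k$.*

*Proof.* (1) Put
$$\mu_i=\max_{j<m_i}w(g_j)=\sum_{l<i}(m_{l+1}/m_l-1)\lambda_l .$$
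We have $\mu_1=0$. By (F1), $(m_{l+1}/m_l)\lambda_l<\lambda_{l+1}$, so telescoping gives $\mu_i<\lambda_i$.

Write the remainder $f\bmod\phi_i$ as $\sum_{j<m_i}c_jg_j$. By hypothesis, some $c_j$ has valuation at most $k-1$. Then (F1) and (F2) give
$$\delta_i\le w(f\bmod\phi_i)\le k-1+\mu_i. \tag{4}$$
This proves the first two inequalities. The third follows from $\lambda_r\le\delta_r/2$.

(2) Since $0<\lambda_1\in\Gamma_i$, we have $[\Gamma_i:\mathbb Z]\ge1/\lambda_1$. Hence
$$a_i[E_i:\mathbb F_q]=\frac{n}{m_1[\Gamma_i:\mathbb Z]}\le\delta_1<k .$$

(3) This is clear if $p\nmid n$, so assume $k\le2p$. The $a_i$ decrease with $i$, so it suffices to prove $a_i<p$ for the least $i$ with $\delta_i\ge k$. By (1), $i\ge2$.

Put $D_j=(m_j/m_{j-1})\lambda_{j-1}$. The number $D_2$ is a positive integer, because $\lambda_1\in\Gamma_2$ and $[\Gamma_2:\mathbb Z]$ divides $m_2/m_1$. We claim that $D_i\ge2$.

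- If $i\ge3$, then $D_i\ge2\lambda_2>2D_2\ge2$.
- If $i=2$ and $D_2=1$, then $\mu_2=D_2-\lambda_1<1$. Then (4) gives $\delta_2<k$, a contradiction.

Therefore $2a_i\le a_iD_i=\delta_{i-1}<k\le2p$. ∎

### 3.3. The greedy step

Assume the hypothesis of Lemma 6, and that $k\le2p$ or $p\nmid n$. Consider all pairs $(i,s)$ as in (F3) with $s\ge k$. There are at most $kn$ of them, since $s<2k$ and $s$ lies in the value group of $\mathbb Q_p(\theta)$. By Lemma 6, each pair satisfies
$$p\nmid d,\qquad d\,[E_i:\mathbb F_q]<k. \tag{5}$$

By (F1), $f$ is $s$-admissible. Put $P_s=R_s(f)$ and
$$W_s=\Bigl\{\overline{p^k\rho(\alpha_i)/u^d}\ :\ \rho\in\mathbb Z_p[x],\ \deg\rho<m_i,\ k+w(\rho)\ge s\Bigr\}.$$
This is an $\mathbb F_q$-subspace of $E_i$, because $\mathbb Z_p[\alpha_i]$ has residue field $\mathbb F_q$. Call $c\in W_s$ *useful* if $c\ne0$ and $P_s+c$ is either reducible or equal to $y$.

**Proposition 7.**

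1. *If no $W_s$ contains a useful element, then $f$ is irreducible modulo $p^k$.*
2. *Let $\rho$ represent a useful $c\in W_s$. Let $F$ be monic of degree $n$, with $F\equiv f+p^k\rho\pmod{p^{2k}}$. Then $F$ is reducible over $\mathbb Q_p$, or $\delta(F)>\delta(f)$.*

*Proof.* (1) Let $F=f+p^k\rho\in\mathcal B(f,k)$, and put $s=w(F)=k+w(\rho)$. A product $gh$ of degree $n$, with $g,h$ monic and nonconstant, has $w(gh)\le\delta(f)$. So $F$ is irreducible if $s>\delta(f)$.

Otherwise, since $s\ge k>\delta_1$, there is an $i\ge2$ with $\delta_{i-1}<s\le\delta_i$. Let $\rho=\sum\rho_j\phi_i^j$ be the $\phi_i$-expansion. By Lemma 6(1), $w(\rho)=s-k<\lambda_i$. Hence $w(\rho_0)=w(\rho)$, and $s\in\Gamma_i$. For $j\ge1$,
$$w(p^k\rho_j)\ge k>\delta_i-\lambda_i\ge(a_i-j)s/a_i .$$
Thus $F$ is $s$-admissible, and $R_s(F)=P_s+c$ with $0\ne c\in W_s$. Since $c$ is not useful, $F$ is irreducible by (F3a).

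(2) Since $s<2k$, the polynomial $F$ is $s$-admissible and $R_s(F)=P_s+c$. If $s=\delta(f)$, the claim follows from (F3b) and (F3c).

Suppose $s<\delta(f)$. If $s<\delta_i$, then $P_s=y^d$ by (F1). Here $d\ge2$, because $P_s=y$ admits no useful element. If $s=\delta_i$, then $i<r$ and (F3d) applies. In both cases $P_s=\psi^j$, with $\psi$ irreducible and $j\ge2$. In particular $d\ge2$, so $P_s+c$ is reducible.

Suppose that $P_s+c=\chi^l$, with $\chi$ irreducible and $l\ge2$. Since $c\ne0$, the polynomials $\psi$ and $\chi$ are coprime. So $\psi^{j-1}\chi^{l-1}$ divides the derivative $P_s'$. This product has degree at least $d$, whereas $P_s'$ is nonzero of degree $d-1$ by (5). This is a contradiction.

Hence $P_s+c$ has two distinct monic irreducible factors, and $F$ is reducible by (F3b). ∎

### 3.4. Finding a useful element

**Lemma 8.** *Let $E/\mathbb F_q$ be a finite extension, and let $W\subseteq E$ be an $\mathbb F_q$-subspace. Let $P\in E[y]$ be monic of degree $d$ prime to $q$, and put $D=d[E:\mathbb F_q]$. If $W$ contains an element that is useful for $P$, one can be found with probability at least $1/2$ in expected time $2^{O(D^2)}(\log q)^{O(1)}$.*

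*Proof.* The cases $d=1$ and $W=0$ are trivial. If $q\le2^{10D}$, enumerate $W$.

Otherwise, first test the roots $c\in E$ of $\operatorname{disc}_y(P+c)$. This polynomial in $c$ has degree $d-1$, because $d$ is prime to $q$. Then test $2^{d+2}$ random elements of $W$.

The first test finds every useful $c$ for which $P+c$ is inseparable. So suppose that $P+c_0=G_0H_0$ is separable, with $c_0\in W$ and $G_0,H_0$ monic and nonconstant.

Using an $\mathbb F_q$-basis of $E$, parametrize by $\mathbb A^D$ the pairs $(G,H)$ of monic polynomials with the same degrees as $G_0,H_0$. Put $h=\dim W$. The condition $GH-P\in W$ defines an algebraic set $X\subseteq\mathbb A^D$ by $D-h$ equations over $\mathbb F_q$, each of degree at most two.

Since $G_0$ and $H_0$ are coprime, the differential of multiplication,
$$(\dot G,\dot H)\mapsto\dot GH_0+G_0\dot H,$$
is bijective. Thus $(G_0,H_0)$ is a smooth rational point of $X$, of local dimension $h$. The unique geometric component $X_0$ through this point is fixed by Frobenius, so it is defined over $\mathbb F_q$. By Bézout's inequality, its degree $\Delta$ is at most $2^D$.

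Cafure and Matera [CM] prove that an absolutely irreducible affine $\mathbb F_q$-variety of dimension $h>0$ and degree $\Delta$ satisfies
$$\bigl|\#X_0(\mathbb F_q)-q^h\bigr|\le(\Delta-1)(\Delta-2)q^{h-1/2}+5\Delta^{13/3}q^{h-1}$$
whenever $q>2(h+1)\Delta^2$. Since $q>2^{10D}$, we obtain $\#X_0(\mathbb F_q)\ge q^h/2$.

Each $P+c$ has at most $2^d$ monic divisors. So at least $q^h/2^{d+1}-1\ge q^h/2^{d+2}$ elements of $W$ are useful. The random test therefore succeeds with probability greater than $1/2$. ∎

### 3.5. The algorithm

If $f\bmod p$ is irreducible, declare $f$ irreducible. Otherwise repeat the following round, keeping the coefficients of $f$ in $[0,p^{2k})$.

1. If $f$ is reducible over $\mathbb Q_p$, output a factorization modulo $p^k$. Use $\gcd(f,f')$ if $f$ is inseparable, and (F4) otherwise.
2. Compute a frame of $f$. If some $\phi_i$ divides $f$ modulo $p^k$, output that factorization.
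3. Search every $W_s$ for a useful element, using Lemma 8. If none is found, declare $f$ irreducible.
4. Otherwise let $\rho$ represent the useful element found. Replace $f$ by $f+p^k\rho$, reduced modulo $p^{2k}$.

*Termination.* By Proposition 7(2), $\delta(f)$ increases strictly from one round to the next unless the algorithm stops. Whenever step 3 is reached, $\delta(f)$ is a rational number in $(0,2k)$ with denominator at most $n$. So there are at most $2kn^2+1$ rounds.

*Correctness.* The class of $f$ modulo $p^k$ never changes, so every factorization that is output is correct. By Proposition 7(1), a declaration of irreducibility is correct unless a search missed a useful element. Repeating each search $O(\log(kn))$ times makes the total probability of a miss at most $1/2$.

*Cost.* By (F1) and (F2), the elements $g_j(\alpha_i)/p^{\lfloor w(g_j)\rfloor}$, for $j<m_i$, form a reduced integral basis of $\mathbb Q_p(\alpha_i)$. Those with $w(g_j)\in\mathbb Z$ reduce to an $\mathbb F_p$-basis of $E_i$. We can take $u$ to be a power of $p$ times some $g_j(\alpha_i)$. Valuations, residues and $P_s$ are therefore computed by linear algebra in polynomial time.

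By (F2), $W_s$ is spanned over $\mathbb F_p$ by the residues of
$$p^{\,s-w(g_j)}g_j(\alpha_i)/u^d,\qquad j<m_i,\quad s-k-w(g_j)\in\mathbb Z_{\ge0}.$$
This spanning set also gives a representative $\rho$ for any element of $W_s$. Finally, by (5), every call to Lemma 8 has $D<k$, and $\log q\le n\log p$. The total expected time is $2^{O(k^2)}(n\log p)^{O(1)}$. This proves Theorem B. ∎
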